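\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bv}{\mathbf v}
\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Strange non-chaotic attractors in the forced Arnold map]
{Strange non-chaotic attractors prevail over mode-locking in the
quasi-periodically forced Arnold circle map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
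We show that the Arnold circle map with a sinusoidal quasi-periodic forcing has a
strange non-chaotic attractor, and is not mode-locked, for a set of twist parameters
whose measure tends to one as the amplitude of the forcing grows. The nonlinearity may
be arbitrarily weak. The result holds for almost every frequency and for every algebraic
irrational frequency, such as the golden mean. This establishes, in the original model,
the attractors found numerically by Ding, Grebogi and Ott in 1989. More generally, we
treat any $C^2$ circle diffeomorphism without rotational symmetry, forced by a
trigonometric polynomial in any number of frequencies. We also construct a continuous
forcing function for which the Arnold family has no mode-locked parameter.
\end{abstract}

\maketitle

\section{Introduction}

Two phenomena compete in families of quasi-periodically forced circle maps (qpf-maps).
One is mode-locking, which is the nonlinear counterpart of a spectral gap. The other is
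the presence of a strange non-chaotic attractor, which is the counterpart of non-uniform
hyperbolicity. We recall both notions. Let $\T=\R/\Z$, and let $T\theta=\theta+\omega$ be
a minimal translation of $\T^d$.

\begin{definition}[Rotation number and mode-locking]
A \emph{qpf-map} is a homeomorphism $f(\theta,x)=(T\theta,f_\theta(x))$ of
$\T^d\times\T$ homotopic to the identity. For a lift $F$ of $f$ to $\T^d\times\R$, the
\emph{rotation number} $\rho(F)=\lim_n (F^n)_\theta(x)/n$ exists and does not depend on
$(\theta,x)$, see \cite{H}. The map $f$ is \emph{mode-locked} if $\rho \bmod 1$ is
constant on a $C^0$ neighbourhood of $f$ among the qpf-maps over $T$.
\end{definition}

\begin{definition}[Strange non-chaotic attractor]
An \emph{invariant graph} of a smooth qpf-map is a measurable $\phi:\T^d\to\T$ with
$f_\theta(\phi(\theta))=\phi(T\theta)$ almost everywhere. Its Lyapunov exponent is
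$\lambda(\phi)=\int\log f_\theta'(\phi(\theta))\,d\theta$. It is a \emph{strange
non-chaotic attractor} (SNA) if $\lambda(\phi)<0$ and $\phi$ is not almost everywhere
equal to a continuous function.
\end{definition}

The standard model for both phenomena is the quasi-periodically forced Arnold circle map
\begin{equation}\label{arnold}
f_{\alpha,\beta,\tau,q}(\theta,x)=\Big(\theta+\omega,\;
x+\tau+\frac{\alpha}{2\pi}\sin(2\pi x)+\beta q(\theta)\Big)
\end{equation}
with a sinusoidal forcing function $q$. Following the discovery of SNA in
\cite{GOPY,H}, Ding, Grebogi and Ott \cite{DGO} reported that this family has SNA on a
Cantor-like set of parameters. Later experiments \cite{FKP,GFPS} found that the
mode-locking plateaus seem to vanish where these attractors appear.

On the side of mode-locking, J.~Wang and Z.~Zhang \cite{WZ}, building on \cite{WZJ,Zha},
proved that for a generic continuous $q$ the mode-locked pairs $(\tau,\alpha)$ are open
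and dense. Their theorem does not describe the dynamics at the other parameters, nor how
much of the parameter space these occupy.

On the side of SNA, the closest results are due to J\"ager \cite{J1,J2}, who adapted the
methods of Young \cite{Y} and Bjerkl\"ov \cite{Bj} to nonlinear maps; see also \cite{WJ}
and the recent work \cite{R}. These methods need the system to be uniformly hyperbolic
away from a few short critical intervals of $\theta$. Thus either the fiber maps must be
strongly hyperbolic, which the Arnold map never is, or the variation of the forcing must
be concentrated on short intervals. For \eqref{arnold} they apply to
$q(\theta)=\cos^p(2\pi\theta)$, or to a multiple of $\arctan(p\sin 2\pi\theta)$, with $p$
very large. To our knowledge the following has remained open.

\begin{quest}\label{quest}
Does the family \eqref{arnold}, with $0<\alpha<1$ and $q(\theta)=\sin(2\pi\theta)$, have
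strange non-chaotic attractors? If so, how does the measure of the corresponding
parameters compare with that of the mode-locking region?
\end{quest}

We answer Question \ref{quest}. For large $\beta$ nearly every $\tau$ gives an SNA, and
the measure of the mode-locking region tends to zero.

\subsection{Statements of the main results}

Let $h:\R\to\R$ be a lift of an orientation preserving $C^2$ circle diffeomorphism. We
assume that $h-\mathrm{id}$ has no period in $(0,1)$. In particular $h'$ is not constant,
and Jensen's inequality gives
\[
\lambda_-:=\int_0^1\log h'\,dx<0<\lambda_+:=\int_0^1h'\log h'\,dx .
\]
For a real trigonometric polynomial $q$ on $\T^d$ and for $\beta>0$ we consider
\begin{equation}\label{family}
f_\tau(\theta,x)=(\theta+\omega,\;h(x)+\tau+\beta q(\theta)),
\end{equation}
and we write $\rho(\tau)$ for the rotation number of the lift given by the same formula.

\begin{definition}\label{admissible}
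The pair $(\omega,q)$ is \emph{admissible} if
\begin{enumerate}
\item $\omega$ is Diophantine: there are $c,\nu>0$ with
$\dist(\langle k,\omega\rangle,\Z)\ge c|k|^{-\nu}$ for all $k\in\Z^d\setminus\{0\}$;
\item for some $k_0\ne0$ with $\hat q(k_0)\neq0$, the number
$\zeta=e^{2\pi i\langle k_0,\omega\rangle}$ has finite transcendence type. This means
that there is $C>0$ such that $|P(\zeta)|\ge\exp(-Ct^C)$ for all $t\ge1$ and all non-zero
integer polynomials $P$ of degree at most $t$ with coefficients bounded by $e^t$.
\end{enumerate}
\end{definition}

\begin{remark}\label{remadm}
Let $q$ be non-constant. Then $(\omega,q)$ is admissible for almost every $\omega$.
Indeed, for an integer $t$ there are at most $(2e^t+1)^{t+1}$ polynomials as above, and
$|P(\zeta)|<e^{-t^4}$ forces $\zeta$ to lie within $e^{-t^3}$ of a root of $P$. So the
Borel--Cantelli lemma applies.

The pair is also admissible whenever $1,\omega_1,\dots,\omega_d$ are algebraic and
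rationally independent. Then (1) is Liouville's inequality. For (2) we use the classical
transcendence measure going back to Gelfond, see \cite{Wa}: if $a\neq0$ and $b$ are
algebraic, $\log a\ne0$ and $b$ is irrational, then $e^{b\log a}$ has finite transcendence
type. We take $\log a=\pi i$ and $b=2\langle k_0,\omega\rangle$.
\end{remark}

Our main result is the following.

\begin{thm}\label{main}
Let $h$ be as above and let $(\omega,q)$ be admissible. There is $c_*>0$ with the
following property. For every small $\eps>0$ and all sufficiently large $\beta$, there is
a set $\Lambda\subset\T$ of measure at least $1-\eps$ such that for every
$\tau\in\Lambda$:
\begin{enumerate}
\item The derivative $\rho'(\tau)$ exists and is at least $c_*$. In particular $f_\tau$
is not mode-locked. The vector $(\omega,\rho(\tau))$ is Diophantine.
\item The map $f_\tau$ has exactly two ergodic invariant probability measures. They are
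carried by invariant graphs $\phi$ and $\psi$ with
\[
|\lambda(\phi)-\lambda_-|<\eps,\qquad|\lambda(\psi)-\lambda_+|<\eps .
\]
For almost every $\theta$ and every $x\ne\psi(\theta)$, the forward orbits of
$(\theta,x)$ and $(\theta,\phi(\theta))$ are asymptotic.
\item The map $f_\tau$ has a unique minimal set, which is the support of each of the two
measures. There is no non-empty open set on which $\phi$ or $\psi$ is almost everywhere
equal to a continuous function. In particular $\phi$ is an SNA.
\end{enumerate}
\end{thm}

The diffeomorphism $h$ may be as close to a rotation as we like. The frequency is fixed
in advance, and no large value of $\beta$ is excluded.

\subsection{Application to quasi-periodically forced Arnold circle maps}

\begin{thm}\label{thmarnold}
Let $q(\theta)=\sin(2\pi\theta)$. The following holds for almost every $\omega$, and for
every algebraic irrational $\omega$. For each $\alpha\in(0,1)$ there are sets
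$\Lambda_\beta\subset\T$, with measure tending to $1$ as $\beta\to\infty$, such that for
$\tau\in\Lambda_\beta$ the map $f_{\alpha,\beta,\tau,q}$ is not mode-locked and has an SNA
which attracts Lebesgue almost every point. The Lyapunov exponent of this SNA converges,
uniformly on $\Lambda_\beta$, to
\[
\log\frac{1+\sqrt{1-\alpha^2}}{2}.
\]
The area of the set of mode-locked $(\tau,\alpha)\in\T\times(0,1)$ tends to $0$ as
$\beta\to\infty$.
\end{thm}

\begin{proof}
By Remark \ref{remadm}, Theorem \ref{main} applies to
$h(x)=x+\frac\alpha{2\pi}\sin(2\pi x)$. Let $\eps$ tend to $0$ slowly with $\beta$. The
displayed number equals $\int_0^1\log(1+\alpha\cos2\pi x)\,dx=\lambda_-$. The last claim
follows by dominated convergence in $\alpha$.
\end{proof}

It is asked in \cite[Section 1.2]{WZ} whether mode-locking is dense in the
$(\tau,\alpha)$-plane for every given forcing. In the class of continuous functions
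considered there, a short independent argument shows that it is not.

\begin{thm}\label{thmcont}
For every irrational $\omega$ there is $q\in C^0(\T)$ such that $f_{\alpha,1,\tau,q}$ is
not mode-locked for any $\tau\in\R$ and $\alpha\in[0,1]$.
\end{thm}

\begin{remark}
We do not decide whether mode-locking is dense for the sinusoidal forcing, nor whether
the minimal set in Theorem \ref{main} is the whole torus.
\end{remark}

\subsection{Idea of the proof}

For large $\beta$, any fixed number of consecutive values of $\beta q(T^j\theta)\bmod 1$
are almost independent and uniform. Random circle maps synchronize orbits, see for
instance \cite{M}. A multiscale argument carries synchronization to all later times for
most $\tau$ (Proposition \ref{sync}). It uses nonlinear versions of the Wegner estimate
and of the avalanche principle of \cite{GS}, and is related to Kr\"uger's multiscale
analysis without independence \cite{K}.

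Synchronization produces an attracting graph, but mode-locked maps have such graphs too.
The main difficulty is to tell the two apart. The number of critical intervals grows with
$\beta$, and we have no control over their resonances. So we do not follow them one by
one. Instead we show that the length of the $n$-th image of a horizontal curve grows
linearly along a sequence of times, which forces $\rho'>0$.

This length is concentrated on thin \emph{fronts} in the $(\tau,\theta)$-space. Across a
front the orbit gains or loses a full turn. When time intervals are concatenated, length
is lost essentially only where fronts of opposite signs overlap. By the pigeonhole
principle there is a scale at which most fronts are monotone, and an increasing front
crosses a decreasing one only once. This bounds the loss (Lemma \ref{cancel}), and the
losses at successive scales are summable. At the initial scale the length is estimated in
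the random model.

\subsection{Notations}

We write $|A|$ for Lebesgue measure, $\|x\|=\dist(x,\Z)$, $x^\pm=\max(\pm x,0)$ and
$e(x)=e^{2\pi ix}$. The constants $C,c>0$ depend only on $h,\omega,q$ and may change from
line to line. Sets of parameters $\tau\in\T$ are identified with subsets of $[0,1)$.

\section{Preliminary}

\subsection{Words and tame orbits}

A \emph{window} is an interval $[a,b]$ with integer endpoints. A \emph{word} on it is a
real sequence $\xi=(\xi_j)_{a\le j<b}$. An \emph{orbit} of $\xi$ is a real sequence
$(x_j)_{a\le j\le b}$ with $x_{j+1}=h(x_j)+\xi_j$. We write $x_j=g_{i,j}(x_i)$, and
\[
X_{i,j}=g_{i,j}(0),\qquad D_{i,j}=g_{i,j}'(x_i)=\prod_{i\le l<j}h'(x_l).
\]
The value $g_{a,b}(x)$ is increasing in $x$ and in each $\xi_j$. Unless stated otherwise,
the word is
\[
\xi_j=\xi_j(\tau,\theta)=\tau+\beta q(T^j\theta).
\]
Then $g_{a,b}(x)-(b-a)\tau$ is $1$-periodic in $\tau$. Hence, for all $\theta,x$ and
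$\delta>0$,
\begin{equation}\label{avg}
\int_0^1\big(g_{a,b}^{\tau+\delta}(x)-g_{a,b}^{\tau-\delta}(x)\big)\,d\tau=2\delta(b-a).
\end{equation}
Since $|X_{0,m+n}-X_{0,m}-X_{m,m+n}|\le1$, we also have
\begin{equation}\label{rot}
\Big|\int X_{0,n}(\tau,\theta)\,d\theta-n\rho(\tau)\Big|\le1 .
\end{equation}
In particular $\rho$ is continuous and non-decreasing.

\begin{definition}
Let $K\geq 1$. An orbit on $[a,b]$ is \emph{forward $K$-tame} if $D_{i,j}\le K$ for all
$a\le i\le j\le b$. It is \emph{backward $K$-tame} if $D_{i,j}\ge1/K$ for all such $i,j$.
\end{definition}

\begin{lemma}\label{wegner}
Fix $\theta$ and a window $[a,b]$ of length at most $n$. Outside a set of $\tau\in\T$ of
measure at most $Cn^2/K$, the orbit with $x_a=0$ is forward $K$-tame and the orbit with
$x_b=0$ is backward $K$-tame.
\end{lemma}

\begin{proof}
For the first orbit, $\partial_\tau x_j=\sum_{a<i\le j}D_{i,j}$ has integral $j-a\le n$
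over $\T$. Moreover $D_{a,j}\le CD_{a+1,j}$. So if the orbit is not tame, then
$\partial_\tau x_j>K/C$ for some $j$, and we apply Markov's inequality. For the second
orbit we use $-\partial_\tau x_i=\sum_{i<j\le b}1/D_{i,j}$ in the same way.
\end{proof}

We set $c_0=1/(4\max(1,\sup|h''/h'|))$.

\begin{lemma}\label{shadow}
Let $(x_j)$ be a forward $K$-tame orbit of $\xi$ on a window $[a,b]$ of length at most
$n$. Let $(\tilde x_j)$ be an orbit of $\tilde\xi$, and put
$r=|\tilde x_a-x_a|+\sum_j|\tilde\xi_j-\xi_j|$. If $nKr\le c_0$, then for all $i\le j$
\[
|\tilde x_j-x_j|\le2Kr,\qquad|\log(\tilde D_{i,j}/D_{i,j})|\le nKr/(2c_0)\le1/2 .
\]
The same holds for a backward $K$-tame orbit, with $|\tilde x_b-x_b|$ in place of
$|\tilde x_a-x_a|$.
\end{lemma}

\begin{proof}
Interpolate the word and the prescribed endpoint linearly, with parameter $u\in[0,1]$. As
long as the orbit is $2K$-tame, the chain rule gives $|\partial_ux_j|\le2Kr$, and
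therefore $|\partial_u\log D_{i,j}|\le nKr/(2c_0)$. Since $e^{1/2}<2$, the orbit remains
$2K$-tame up to $u=1$.
\end{proof}

\subsection{Collapsing windows}

\begin{definition}
A word on $[a,b]$, or simply the window $[a,b]$, is \emph{$\eps$-collapsing} if there are
closed arcs $U,A\subset\T$ of length at most $\eps$ with
$g_{a,b}(\T\setminus U)\subset A$. Equivalently, $g_{a,b}$ maps some interval of length at
most $\eps$ onto an interval of length at least $1-\eps$.
\end{definition}

In this case $g_{a,b}^{-1}(\T\setminus A)\subset U$. Hence the next lemma also has a
time-reversed version, with the roles of $U$ and $A$ exchanged.

\begin{lemma}\label{collapse}
Let $[a,b]$ have length at most $n$. Assume that $[a',b']\subset[a,b]$ is
$\eps$-collapsing with arcs $U,A$, and that $10nK^2\eps\le c_0$.
\begin{enumerate}
\item Every forward $K$-tame orbit satisfies $\dist(x_{b'},A)\le2K\eps$ and
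$D_{a',b'}\le2nK\eps/c_0$.
\item For two forward $K$-tame orbits $(x_j)$, $(y_j)$ there is $p\in\Z$ such that
$|x_j-y_j-p|\le10K^2\eps$ for all $b'\le j\le b$.
\item If $[a,b]$ carries a forward $K$-tame orbit and a backward $K$-tame orbit, then
$[a,b]$ is $2K\eps$-collapsing.
\end{enumerate}
\end{lemma}

\begin{proof}
Some point within $\eps$ of $x_{a'}$ lies outside $U$ and is sent into $A$. So Lemma
\ref{shadow} gives the first bound in (1). Let $r=c_0/(nK)$. The points outside $U$ and
within $r$ of $x_{a'}$ form a set of measure at least $r$. This set is sent into $A$ with
derivative at least $D_{a',b'}/2$, which gives the second bound.

By (1), $\|x_{b'}-y_{b'}\|\le5K\eps$, and (2) follows from Lemma \ref{shadow}.

By (1) again, $A$ lies within $3K\eps$ of the forward tame orbit. Lemma \ref{shadow} gives
$|g_{b',b}(A)|\le2K\eps$. Symmetrically $|g_{a,a'}^{-1}(U)|\le2K\eps$. This proves (3).
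\end{proof}

\subsection{Equidistribution}

Let $\mathcal P$ be the space of real trigonometric polynomials with frequencies in
$\operatorname{supp}\hat q\cup\{0\}$, and put $[u]=\max_{k\ne0}|\hat u(k)|$. There is
$\kappa_0>0$ such that
\begin{equation}\label{vdc}
\Big|\int e(u(\theta)+\langle l,\theta\rangle)\,d\theta\Big|\le C_l\,[u]^{-\kappa_0},
\qquad u\in\mathcal P,\ l\in\Z^d .
\end{equation}
Indeed, the $u\in\mathcal P$ with $[u]=1$ and zero mean form a compact family of
non-constant analytic functions. So at each point some derivative of positive and bounded
order is uniformly bounded away from zero. Then \eqref{vdc} follows from van der Corput's
estimate \cite[Chapter VIII, Proposition 5]{S} and a partition of unity.

For $\bm\in\Z^L$ we have $\sum_{j<L} m_j\xi_j=\tau\sum_{j<L} m_j+u_\bm(\theta)$, where
\begin{equation}\label{um}
u_\bm=\beta\sum_{j=0}^{L-1}m_j\,q\circ T^j\in\mathcal P,\qquad
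[u_\bm]\ge c\beta\Big|\sum_{j=0}^{L-1}m_j\zeta^j\Big| .
\end{equation}
Since $\zeta$ is transcendental, Weyl's criterion gives the following.

\begin{lemma}\label{equi}
Fix $L$, and let $\theta$ be uniformly distributed. As $\beta\to\infty$, the law of
$(\theta,\xi_0,\dots,\xi_{L-1})$ on $\T^d\times\T^L$ converges weakly to Lebesgue measure,
uniformly in $\tau$.
\end{lemma}

\section{A criterion for the absence of cancellation}

The lemma below concerns an array of increments $d_i^p$ which are close to integers. It
says that if there is little cancellation when we sum over $p$, then there is little
cancellation when we sum over $i$. In the application, $p$ labels nearby values of
$\theta$ and $i$ labels consecutive windows.

\begin{lemma}\label{cancel}
Let $r,n,Q$ be positive integers and let $0<\eta\le1/Q$. For $1\le i\le r$ and
$0\le p\le Q$, let $G_i^p:\R\to\R$ be continuous and non-decreasing, with
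$G_i^p(\tau+1)=G_i^p(\tau)+n$. Assume that for $0\le p<Q$
\begin{equation}\label{sandwich}
G_i^p(\tau-\eta)\le G_i^{p+1}(\tau)\le G_i^p(\tau+\eta),
\end{equation}
and put $d_i^p=G_i^{p+1}-G_i^p$. Then for every measurable $S\subset[0,1]$,
\begin{align*}
\sum_p\int_S\Big(\sum_i|d_i^p|-\Big|\sum_id_i^p\Big|\Big)d\tau
&\le4\sum_i\int_S\Big(\sum_p|d_i^p|-\Big|\sum_pd_i^p\Big|\Big)d\tau\\
&\quad+2\sum_{i,p}\int_S\|d_i^p\|\,d\tau+32r^2n^2\eta .
\end{align*}
\end{lemma}

\begin{proof}
We first single out the first passages through each level. If
$G_i^0(\tau)<z\le G_i^Q(\tau)$, let $p_i^+(\tau,z)$ be the least $p$ with
$G_i^{p+1}(\tau)\ge z$. If $G_i^Q(\tau)\le z<G_i^0(\tau)$, let $p_i^-(\tau,z)$ be the least
$p$ with $G_i^{p+1}(\tau)\le z$. Define
\[
P_i^p(\tau)=|\{z: p_i^+(\tau,z)=p\}|,\qquad M_i^p(\tau)=|\{z: p_i^-(\tau,z)=p\}| .
\]
Then $P_i^p\le(d_i^p)^+$, $M_i^p\le(d_i^p)^-$ and
$\sum_p(P_i^p+M_i^p)=|\sum_pd_i^p|$. So the remainders $B_i^p=|d_i^p|-P_i^p-M_i^p$ are
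non-negative, and
\begin{equation}\label{back}
\sum_pB_i^p=\sum_p|d_i^p|-\Big|\sum_pd_i^p\Big| .
\end{equation}

We claim that for all $i,j$,
\begin{equation}\label{bilinear}
\sum_p\int_0^1P_i^pM_j^p\,d\tau\le4n^2\eta .
\end{equation}
The left side equals $\iint|I(z,z')|\,dz\,dz'$, where $I(z,z')$ is the set of
$\tau\in[0,1]$ at which $p_i^+(\tau,z)$ and $p_j^-(\tau,z')$ are defined and equal. The
first of these is non-increasing in $\tau$, and the second is non-decreasing. So their
common value $p$ is constant on $I(z,z')$. For $\tau_1,\tau_2\in I(z,z')$ we obtain
\[
G_i^p(\tau_2)<z\le G_i^{p+1}(\tau_1)\le G_i^p(\tau_1+\eta),
\]
hence $\tau_2<\tau_1+\eta$. Thus $|I(z,z')|\le\eta$. By \eqref{sandwich} and $Q\eta\le1$,
the set $I(z,z')$ is empty unless $z\in[G_i^0(0),G_i^0(2)]$ and
$z'\in[G_j^0(-1),G_j^0(1)]$. Both intervals have length $2n$, and \eqref{bilinear}
follows.

Now fix $\tau$ and $p$, and drop them from the notation. We have
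\[
d_i^+\le P_i1_{\{P_i\ge1/4\}}+2B_i+\|d_i\| .
\]
To see this, let $d_i>0$, so that $d_i=P_i+B_i$. The bound is clear if $P_i\ge1/4$ or
$d_i\le1/2$, and in the remaining case $B_i\ge d_i/2$. The same bound holds for $d_i^-$
with $M_i$ in place of $P_i$. If two numbers $x,y$ belong to $\{0\}\cup[1/4,\infty)$, then
$\min(x,y)\le4xy$. Therefore
\begin{align*}
\sum_i|d_i|-\Big|\sum_id_i\Big|&=2\min\Big(\sum_id_i^+,\sum_id_i^-\Big)\\
&\le8\sum_{i,j}P_iM_j+4\sum_iB_i+2\sum_i\|d_i\| .
\end{align*}
We sum over $p$, integrate over $S$, and use \eqref{back} and \eqref{bilinear}.
\end{proof}

\section{Positive derivative of the rotation number}\label{secrho}

Given a large integer $s_0$, we define the scales
\[
s_{k+1}=s_k^2,\qquad w_k=2^{s_k},\qquad n_k=w_k^2 .
\]
In Sections \ref{secrho}, \ref{secsna} and \ref{secsync}, $s_0$ is large depending on
$h,\omega,q$, and then $\beta$ is large depending on $s_0$.

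\begin{prop}\label{sync}
There is $\kappa\in(0,1)$, depending only on $\omega$ and $q$, and there are sets
$S\subset\T$ and $E_k\subset\T^d$ with
\[
|S|\ge1-1/s_0,\qquad|E_k|\le w_k^{-\kappa},
\]
such that the following holds for all $k\ge0$. If $\tau\in S$ and $\theta\notin E_k$, then
$[0,w_k]$ contains a $2^{-s_k^{10}}$-collapsing window.
\end{prop}

The proof of Proposition \ref{sync} is postponed to Section \ref{secsync}. It is
important that $E_k$ does not depend on $\tau$.

Fix $\bv\in\R^d$ with $\sup|\partial_\bv q|=1$. For $0<\eta\le1$ and a function
$u(\tau,\theta)$, let
\[
\Delta_\eta u(\tau,\theta)=u(\tau,\theta+\eta\bv/\beta)-u(\tau,\theta).
\]
This shift of $\theta$ moves each $\xi_j$ by at most $\eta$. By monotonicity,
\begin{equation}\label{dom}
X_{a,b}(\tau-\eta,\theta)\le X_{a,b}(\tau,\theta+\eta\bv/\beta)\le X_{a,b}(\tau+\eta,\theta).
\end{equation}
Together with \eqref{avg}, this gives for every $\theta$
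\begin{equation}\label{L1}
\int_0^1|\Delta_\eta X_{a,b}|\,d\tau\le2\eta(b-a).
\end{equation}
We measure the length of an iterated horizontal curve, at resolution $\eta$, by
\[
V(n,\eta)(\tau)=\frac1{n\eta}\int|\Delta_\eta X_{0,n}(\tau,\theta)|\,d\theta .
\]
By \eqref{L1} and the triangle inequality, for every positive integer $Q\le 1/\eta$,
\begin{equation}\label{Vmono}
\int_0^1V(n,\eta)\,d\tau\le2,\qquad V(n,Q\eta)\le V(n,\eta).
\end{equation}

Let $\eta_0=2^{-s_0^2}$. The next two propositions say that $V$ is positive at the first
scale, and that little of it is lost afterwards.

\begin{prop}\label{initial}
There is $c_1>0$, independent of $s_0$ and $\beta$, such that $V(n_0,\eta_0)(\tau)\ge c_1$
for every $\tau$.
\end{prop}

\begin{prop}\label{persist}
There is a sequence $\eta_k\to0$, starting with $\eta_0$, such that the functions
$V_k=V(n_k,\eta_k)$ satisfy $\int_S(V_k-V_{k+1})^+\,d\tau\le C/s_k$ for all $k\ge0$.
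\end{prop}

\begin{cor}\label{deriv}
We have $\rho'(\tau)\ge c_1/4$ outside a set of measure at most $C/s_0$.
\end{cor}

\begin{proof}
Let $V_*=\inf_kV_k$. Then $V_*\ge V_0-\sum_k(V_k-V_{k+1})^+$. By the two propositions and
Markov's inequality, $V_*\ge c_1/2$ outside a set of measure at most $C/s_0$. On the other
hand, for $\tau_1<\tau_2$, \eqref{dom} and \eqref{rot} give
\begin{align*}
\int_{\tau_1}^{\tau_2}V_k\,d\tau
&\le\frac2{n_k}\int\big(X_{0,n_k}(\tau_2+\eta_k,\theta)-X_{0,n_k}(\tau_1-\eta_k,\theta)\big)d\theta\\
&\le2\big(\rho(\tau_2+\eta_k)-\rho(\tau_1-\eta_k)\big)+4/n_k .
\end{align*}
Letting $k\to\infty$ we get
$\int_{\tau_1}^{\tau_2}V_*\le2(\rho(\tau_2)-\rho(\tau_1))$. Hence $\rho'\ge V_*/2$ almost
everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{persist}]
Assume that $\eta_k\in[2^{-s_k^2},1]$ has been chosen. We write
\[
s=s_k,\quad w=w_k,\quad n=n_k,\quad N=n_{k+1},\quad r=N/n,\quad Q=N^2=2^{4s^2}.
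\]

\emph{Step 1: the choice of the resolution.} By \eqref{Vmono}, the integrals of
$V(n,\eta_kQ^{-i})$ increase with $i$ and lie in $[0,2]$. So for some $1\le i\le s$, the
number $\eta=\eta_kQ^{-i}$ satisfies
\begin{equation}\label{pigeon}
\int_0^1\big(V(n,\eta)-V(n,Q\eta)\big)\,d\tau\le2/s .
\end{equation}
We set $\eta_{k+1}=\eta$. Then $2^{-s^4}\le\eta\le1/Q$, so the induction can continue, and
$V(n,\eta)\ge V_k$. We write $\Delta=\Delta_\eta$ and $\theta'=\theta+\eta\bv/\beta$.

Let $K=2^{s^5}$. Let $\Omega$ be the set of $(\tau,\theta)\in S\times\T^d$ such that, both
at $\theta$ and at $\theta'$, all the orbits $(X_{a,j})_{a\le j\le N}$ with $0\le a< N$
are forward $K$-tame. By Lemma \ref{wegner}, the complement of $\Omega$ in $S\times\T^d$
has measure at most $CN^3/K$. The integrands in Steps 2 and 3 are $O(N)$ by \eqref{dom}.
So this complement contributes at most $CN^4/K\le\eta$ to their integrals. On $\Omega$,
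Lemma \ref{collapse}(2) applies to the collapsing windows given by Proposition
\ref{sync}, with an error $10K^22^{-s^{10}}\le1/K$.

\emph{Step 2: the increments are almost integers.} Let $(\tau,\theta)\in\Omega$, and
assume that $T^{n-w}\theta$ and $T^{n-w}\theta'$ are not in $E_k$. Then
$\|X_{0,n}-X_{n-w,n}\|\le1/K$ both at $\theta$ and at $\theta'$. Hence
\[
\|\Delta X_{0,n}\|\le|\Delta X_{n-w,n}|+2/K .
\]
The other $\theta$ form a set of measure at most $2w^{-\kappa}$, and for them we use
$\|\Delta X_{0,n}\|\le|\Delta X_{0,n}|$. By \eqref{L1} and $n=w^2$, we obtain
\begin{equation}\label{integer}
\int_S\int\|\Delta X_{0,n}\|\,d\theta\,d\tau\le Cn\eta w^{-\kappa}.
\end{equation}

\emph{Step 3: the increments are almost additive.} Given $\theta$, we call
$t\in n\Z\cap(0,N)$ a \emph{cut} if none of $T^{t-w}\theta$, $T^t\theta$,
$T^{t-w}\theta'$, $T^t\theta'$ lies in $E_k$. Let $(\tau,\theta)\in\Omega$, let $t$ be a
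cut, and let $t+w\le b\le N$. The orbits started at times $0$ and $t-w$ synchronize in
$[t-w,t]$. The orbits started at times $t-w$ and $t$ synchronize in $[t,t+w]$. Thus, both
at $\theta$ and at $\theta'$,
\begin{align*}
X_{0,b}-X_{t-w,b}&=X_{0,t}-X_{t-w,t}+O(1/K),\\
X_{t-w,b}-X_{t,b}&=X_{t-w,t+w}-X_{t,t+w}+O(1/K).
\end{align*}
Adding these, we get $X_{0,b}=X_{0,t}+X_{t,b}+J_t+O(1/K)$, where
\[
J_t=X_{t-w,t+w}-X_{t-w,t}-X_{t,t+w}.
\]
The cuts divide $[0,N]$ into pieces $[a,b]$ which do not depend on $\tau$. By induction
on the cuts,
\[
\Delta X_{0,N}=\sum_{\text{pieces}}\Delta X_{a,b}+\sum_{\text{cuts}}\Delta J_t+O(N/K).
\]
By \eqref{L1}, $\sum_t\int_0^1|\Delta J_t|\,d\tau\le8rw\eta=8N\eta/w$. The total length of
the pieces longer than $n$ is at most $2n$ times the number of points of $n\Z\cap(0,N)$
which are not cuts. Its mean over $\theta$ is therefore at most $8Nw^{-\kappa}$. We apply
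\eqref{L1} to these long pieces and to the windows $[(i-1)n,in]$ inside them. This gives
\begin{equation}\label{additive}
\int_S\int\Big|\Delta X_{0,N}-\sum_{i=1}^r\Delta X_{(i-1)n,in}\Big|\,d\theta\,d\tau
\le CN\eta w^{-\kappa}.
\end{equation}

\emph{Step 4: conclusion.} For each $\theta$, the functions
$G_i^p(\tau)=X_{(i-1)n,in}(\tau,\theta+p\eta\bv/\beta)$ satisfy the hypotheses of Lemma
\ref{cancel}, by \eqref{dom}. We integrate its conclusion over $\theta$ and divide by
$QN\eta$. Using the translation invariance of $d\theta$, \eqref{pigeon} and
\eqref{integer}, we find
\[
\int_S\Big(V(n,\eta)-\frac1{N\eta}\int\Big|\sum_i\Delta X_{(i-1)n,in}\Big|\,d\theta\Big)d\tau
\le\frac8s+Cw^{-\kappa}+\frac{32N}Q\le\frac Cs .
\]
The integrand is non-negative. So \eqref{additive} gives
$\int_S(V(n,\eta)-V(N,\eta))^+\,d\tau\le C/s$. Since $V_k\le V(n,\eta)$ and
$V_{k+1}=V(N,\eta)$, the proof is complete.
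\end{proof}

\begin{proof}[Proof of Proposition \ref{initial}]
Write $n=n_0$ and $\eta=\eta_0$, and note that $n^6\eta\le1$. For $\xi\in\R^n$ let
$X(\xi)=g_{0,n}(0)$. Let $\PP$ and $\E$ refer to independent $\xi_j$, uniform in $[0,1]$.
By Lemma \ref{equi}, uniformly in $\tau$,
\begin{equation}\label{limit}
\lim_{\beta\to\infty}V(n,\eta)(\tau)
=\frac1{n\eta}\int\E|X(\xi+\eta b(\theta))-X(\xi)|\,d\theta,
\end{equation}
where $b_j(\theta)=\partial_\bv q(T^j\theta)$.

Fix $b\in[-1,1]^n$ and let $\one=(1,\dots,1)$. Along the orbit of $\xi$ with $x_0=0$, put
\[
W(\xi)=\sum_{i=1}^nD_{i,n},\qquad R(\xi)=\frac1{W(\xi)}\sum_{i=1}^nb_{i-1}D_{i,n}.
\]
Define $\sigma_\xi(y)$ by $X(\xi+\sigma_\xi(y)\one+yb)=X(\xi)$. Then $\sigma_\xi(0)=0$ and
\[
\sigma_\xi'(y)=-R(\xi+\sigma_\xi(y)\one+yb)\in[-1,1].
\]
Consider the region between the graphs of $\tau\mapsto X(\xi+\tau\one)$ and
$\tau\mapsto X(\xi+\tau\one+\eta b)$ in the cylinder $\R^2/\Z(1,n)$. We compute its area
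by vertical slices and by horizontal slices, and average over $\xi$. Since
$\partial_\tau X(\xi+\tau\one)=W(\xi+\tau\one)$, the result is
\begin{equation}\label{area}
\E|X(\xi+\eta b)-X(\xi)|=\E\big(W(\xi)|\sigma_\xi(\eta)|\big)
=\sum_{j=1}^n\E_j|\sigma_\xi(\eta)|,
\end{equation}
where $\E_j$ refers to the measure $\PP_j=D_{j,n}\PP$. Under $\PP$ the points
$x_1,\dots,x_{n-1}\in\T$ are independent and uniform. So $\PP_j$ is a probability measure
under which they remain independent. The point $x_i$ is uniform for $i<j$, and has
density $h'$ for $i\ge j$.

It follows that $\E_jD_{i,i'}\le C$ for $i\le i'\le j$, and $\E_j(1/D_{i,i'})=1$ for
$j\le i\le i'$. Hence, with $\PP_j$-probability at least $1-C/n$, the orbit is forward
$n^3$-tame on $[0,j]$ and backward $n^3$-tame on $[j,n]$. For $0\le y\le\eta$, the orbit
of $0$ under the word $\xi+\sigma_\xi(y)\one+yb$ has the same two endpoints as the orbit
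under $\xi$. On the above event we apply Lemma \ref{shadow} on $[0,j]$ and on $[j,n]$,
with $r\le2n\eta$. Every $D_{i,n}$ changes by a factor $1+O(n^5\eta)$, so $R$ changes by
$O(1/n)$. Therefore
\begin{equation}\label{linear}
\E_j|\sigma_\xi(\eta)|\ge\eta\,(\E_j|R|-C/n).
\end{equation}

We claim that $\E_j|R|\ge c|b_{j-1}|$ for $2\le j\le n-1$. Put $u_i=D_{i,n}/D_{j,n}$. Then
$R=Y/\sum_iu_i$, where
\[
Y=\sum_ib_{i-1}u_i=b_{j-1}+Z_-h'(x_{j-1})+Z_+/h'(x_j)
\]
and $(Z_-,Z_+)$ is independent of $(x_{j-1},x_j)$. The bounded random variables $1$,
$h'(x_{j-1})$ and $1/h'(x_j)$ are linearly independent, and their joint law depends only
on $h$. All norms on their span are equivalent. So, conditionally on $Z_\pm$, the mean of
$|Y|$ is at least $c\max(|b_{j-1}|,\sup|Y|)$. It follows that
$\PP_j(|Y|\ge c_2|b_{j-1}|)\ge c_2$ for some $c_2=c_2(h)>0$. Moreover
$\E_j\sqrt{u_i}=\mu^{|i-j|}$, where $\mu=\int_0^1\sqrt{h'}<1$. So
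$\E_j(\sum_iu_i)^{1/2}\le C$, and $\PP_j(\sum_iu_i>C_2)\le c_2/2$ for some $C_2=C_2(h)$.
This proves the claim.

By the claim, \eqref{area} and \eqref{linear}, the limit in \eqref{limit} is at least
$c\int|\partial_\bv q|\,d\theta-C/n$. This concludes the proof.
\end{proof}

\section{Strange non-chaotic attractors}\label{secsna}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c_*=c_1/4$. We start from the set $S$ and remove sets whose total measure is less
than $\eps/2$ when $s_0$ and $\beta$ are large.

\emph{Item (1).} The bound on $\rho'$ is Corollary \ref{deriv}. The set $Z$ of
$z\in\R$ such that $(\omega,z)$ is not Diophantine has measure zero. Since $\rho$ is
continuous and monotone, $\int_{\rho^{-1}(Z)}\rho'\,d\tau\le|Z|=0$. So
$\rho(\tau)\notin Z$ for almost every $\tau$ with $\rho'(\tau)>0$.

\emph{Item (2).} We use the Borel--Cantelli lemma, Proposition \ref{sync}, and Lemma
\ref{wegner} with $K=n^4$. For almost every $(\tau,\theta)\in S\times\T^d$ and all large
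$n$, say $w_k\le n<w_{k+1}$, each of the windows $[0,n]$ and $[-n,0]$ contains a
$2^{-s_k^{10}}$-collapsing window, and its two orbits in Lemma \ref{wegner} are
$n^4$-tame. By Lemma \ref{collapse}(3), both windows are $n^{-10}$-collapsing.

Let $U_n$ be the arc $U$ of $[0,n]$, and let $A_n$ be the arc $A$ of $[-n,0]$. The images
of $U_n$ and $U_{n+1}$ under $g_{0,n+1}$ both have length greater than $1/2$, so these two
arcs meet. As their lengths are summable, the arcs $U_n$ converge to a point
$\psi(\theta)$. Symmetrically, the arcs $A_n$ converge to a point $\phi(\theta)$. By Lemma
\ref{collapse}(1), we have in $\T$
\[
\phi(\theta)=\lim_nX_{-n,0},\qquad\psi(\theta)=\lim_ng_{0,n}^{-1}(0).
\]
These formulas show that $\phi$ and $\psi$ are measurable in $(\tau,\theta)$, and that they
are invariant graphs for almost every $\tau\in S$. Two points different from
$\psi(\theta)$ lie outside $U_n$ for large $n$, so their forward orbits are asymptotic.

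We now compute the exponents. Apply Lemma \ref{wegner} and Lemma \ref{collapse}(2) with
$K=2^{s_k^5}$. They give $\|X_{-w_{k+1},0}-X_{-w_k,0}\|\le1/K$ outside a subset of
$S\times\T^d$ of measure at most $2w_k^{-\kappa}$. We sum over $k$, and argue in the same
way with time reversed. This gives
\[
\int_S\int\big(\|\phi-X_{-w_0,0}\|+\|\psi-g_{0,w_0}^{-1}(0)\|\big)\,d\theta\,d\tau
\le Cw_0^{-\kappa}.
\]
For independent uniform $\xi_j$, the point $X_{-w_0,0}=h(X_{-w_0,-1})+\xi_{-1}$ is uniform
in $\T$. The point $y=g_{0,w_0}^{-1}(0)$ has density $h'$, because
$h(y)=g_{1,w_0}^{-1}(0)-\xi_0$ is uniform. Since $\log h'$ is Lipschitz, Lemma \ref{equi}
shows that for large $\beta$
\[
\int_S\big(|\lambda(\phi)-\lambda_-|+|\lambda(\psi)-\lambda_+|\big)\,d\tau\le Cw_0^{-\kappa}.
\]
By Markov's inequality, the bounds in item (2) hold outside a set of $\tau$ of measure at
most $Cw_0^{-\kappa}/\eps$.

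Fix a remaining $\tau$. Then $\lambda(\phi)<0<\lambda(\psi)$, so $\phi\ne\psi$ almost
everywhere by the ergodicity of $T$. Thus $\phi$ attracts every $x\neq\psi(\theta)$, for
almost every $\theta$. Let $\mu_\phi$ and $\mu_\psi$ be the lifts of Lebesgue measure to
the two graphs. They are ergodic. An ergodic measure $\mu\ne\mu_\psi$ projects to Lebesgue
measure and gives no mass to the graph of $\psi$. Its typical points therefore have the
Birkhoff averages of $\mu_\phi$, and $\mu=\mu_\phi$.

\emph{Item (3).} Let $\mathcal M$ be a minimal set. It carries at least one of the two
measures. Suppose that it carries only $\mu_\phi$. By unique ergodicity there is $n$ such
that $g_{0,n}'\le1/4$ on $\mathcal M$. Hence $g_{0,n}'\le1/2$ within some distance
$\delta>0$ of $\mathcal M$. If $\tau'$ is close to $\tau$, then
$|g_{0,n}^{\tau'}-g_{0,n}^\tau|\le\delta/2$ everywhere. By induction, the lifted orbits of
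a point of $\mathcal M$ for the parameters $\tau$ and $\tau'$ are within $\delta$ of each
other at all positive multiples of $n$. So $\rho(\tau')=\rho(\tau)$, contrary to item (1).
The same argument for the inverse map shows that $\mathcal M$ cannot carry only
$\mu_\psi$. By minimality,
$\mathcal M=\operatorname{supp}\mu_\phi=\operatorname{supp}\mu_\psi$.

Finally, suppose that one of the graphs is almost everywhere equal to a continuous
function on a non-empty open set. By invariance and the minimality of $T$, the same is
true on all of $\T^d$. Then $\mathcal M$ is a continuous graph, so $\phi=\psi$ almost
everywhere. This is a contradiction.
\end{proof}

\section{A forcing function without mode-locking}

The construction below adds terms which vary slowly along the orbits of $T$. Continuous
potentials whose spectrum contains an interval, a related phenomenon for Schr\"odinger
operators, were constructed in \cite{ADZ}.

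\begin{proof}[Proof of Theorem \ref{thmcont}]
Let $\rho_q(\tau,\alpha)$ be the rotation number of the natural lift of
$f_{\alpha,1,\tau,q}$. The estimate \eqref{rot} holds for all continuous $q$ and all
$\alpha\in[0,1]$, so $\rho_q$ is continuous. We say that $q$ is \emph{$\eps$-steep} if
$\rho_q(\tau+\eps,\alpha)>\rho_q(\tau-\eps,\alpha)$ for all $\tau$ and $\alpha$. The
function $q_1=0$ is $\frac12$-steep.

Let $q$ be $\eps$-steep, and put $\tilde q(\theta)=q(\theta)+\eps\cos(2\pi m\theta)$. Let
the integer $m$ tend to infinity along a sequence with $\|m\omega\|\to0$. Then
$(\theta,m\theta)$ equidistributes in $\T^2$, and on orbit segments of any fixed length
the added term is asymptotically constant. By \eqref{rot},
\[
\rho_{\tilde q}(\tau,\alpha)\longrightarrow\int_0^1\rho_q(\tau+\eps\cos2\pi u,\alpha)\,du
\]
uniformly in $(\tau,\alpha)$. The limit is strictly increasing in $\tau$. Indeed, equal
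values at $\tau<\tau'$ would make $\rho_q(\cdot,\alpha)$ constant on
$[\tau-\eps,\tau'+\eps]$. By periodicity in $\tau$ and compactness, $\tilde q$ is
$\eps/2$-steep for a suitable $m$.

We obtain $2^{-j}$-steep functions $q_j$ with $\sup|q_{j+1}-q_j|\le2^{-j}$. Their limit
$q$ satisfies $\sup|q-q_j|\le2\cdot2^{-j}$. By monotonicity, $q$ is $3\cdot2^{-j}$-steep
for every $j$. Hence $\rho_q$ is strictly increasing in $\tau$ for every $\alpha$.
\end{proof}

\section{Proof of Proposition \ref{sync}}\label{secsync}

This section relies only on Section 2. Let $\ell$ be a positive integer, and let
$K\ge\ell^{20}$ be large. A word of length $2\ell$ is \emph{regular} if both of its halves
are $K^{-4}$-collapsing, and it has a forward $K$-tame orbit and a backward $K$-tame
orbit. It is \emph{stable} if every word within distance $K^{-10}$ of it, in the supremum
norm, is regular. These properties depend only on the word modulo $1$.

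\begin{lemma}\label{chain}
If the windows $[(i-1)\ell,(i+1)\ell]$ are regular for $1\le i\le2m$, then
$[0,(2m+1)\ell]$ is $2^{-m}$-collapsing.
\end{lemma}

\begin{proof}
Let $\eps=K^{-4}$ and $r=c_0/(4\ell K)$. Let $U_i,A_i$ be the arcs of
$[i\ell,(i+1)\ell]$, and let $N_i$ be the $r$-neighbourhood of $A_i$. Take a forward tame
orbit on $[(i-1)\ell,(i+1)\ell]$. By Lemma \ref{collapse}(1), $N_{i-1}$ lies within $2r$
of $x_{i\ell}$, and $x_{(i+1)\ell}$ lies within $2K\eps\le r/2$ of $A_i$. By Lemma
\ref{collapse}(1) and Lemma \ref{shadow}, the derivative of $g_{i\ell,(i+1)\ell}$ within
$2r$ of $x_{i\ell}$ is at most $8\ell K\eps/c_0\le1/4$. So this map sends $N_{i-1}$ into
$N_i$ and contracts it by a factor $4$.

It follows that the last $m$ windows of length $\ell$ send $A_m$ to an arc of length at
most $2^{-m}$. Symmetrically, $|g_{0,m\ell}^{-1}(U_m)|\le2^{-m}$.
\end{proof}

\begin{lemma}\label{stable}
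Fix $\theta$. The set of $\tau$ for which both halves of $[0,2\ell]$ are
$K^{-5}$-collapsing, but $[0,2\ell]$ is not stable, has measure at most $C\ell^2/K$.
\end{lemma}

\begin{proof}
Let $\eps=K^{-4}$ and $\delta=K^{-10}$. By Lemma \ref{wegner} we may assume that there are
forward and backward $K/2$-tame orbits. By Lemma \ref{shadow}, every word within distance
$\delta$ then has $K$-tame orbits of both kinds.

Take a grid of $\lceil4/\eps\rceil$ equally spaced points in $\T$, and let $g^\tau$ be the
map of one of the two halves. By \eqref{avg}, outside a set of $\tau$ of measure at most
$C\ell\delta\eps^{-2}=C\ell K^{-2}$, we have $g^{\tau+\delta}-g^{\tau-\delta}\le\eps/4$ on
the grid. By monotonicity, a perturbation of the word by at most $\delta$ then moves the
image of each grid point by at most $\eps/4$. Enlarge the arc $U$ so that its endpoints
are on the grid. Its length is at most $K^{-5}+\eps/2\le\eps$. Its image under the
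perturbed map has length at least $1-K^{-5}-\eps/2\ge1-\eps$.
\end{proof}

The next lemma is a quantitative form of synchronization in the random model.

\begin{lemma}\label{random}
There is $\gamma=\gamma(h)<1$ such that, for $0<\eps<1$, the set of words in $\T^\ell$
which are not $\eps$-collapsing has measure at most $C\eps^{-3/2}\gamma^\ell$.
\end{lemma}

\begin{proof}
Let $\chi(u)=\sqrt{u(1-u)}$. For $0<u<1$, the function $x\mapsto h(x+u)-h(x)$ has mean
$u$. It is not constant, by our assumption on $h$. By strict concavity, the continuous
function
\[
u\mapsto\frac1{\chi(u)}\int_0^1\chi(h(x+u)-h(x))\,dx
\]
is less than $1$ on $(0,1)$. At both endpoints it tends to $\int_0^1\sqrt{h'}<1$. So its
supremum $\gamma$ is less than $1$.

We iterate an arc by a uniformly random word. At each positive time, its left endpoint is
uniform and independent of its length. So its final length $u$ satisfies
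$\E\chi(u)\le\gamma^{\ell-1}$. Now divide $\T$ into $\lceil1/\eps\rceil$ equal arcs, with
final lengths $u_i$. If the word is not $\eps$-collapsing, then
\[
\eps<1-\max_iu_i\le\sum_iu_i(1-u_i)\le\Big(\sum_i\chi(u_i)\Big)^2 .
\]
We conclude by Markov's inequality.
\end{proof}

Let $\mathcal A_n\varphi=\frac1n\sum_{j<n}\varphi\circ T^j$. Since $\omega$ is Diophantine,
there is $a>0$ such that every Lipschitz function $\varphi$ on $\T^d$ satisfies
\begin{equation}\label{birkhoff}
\sup\Big|\mathcal A_n\varphi-\int\varphi\Big|\le Cn^{-a}\operatorname{Lip}(\varphi).
\end{equation}
This is standard: one replaces $\varphi$ by a Fej\'er mean whose degree is a small power
of $n$, and sums geometric series. In particular, every orbit of $T$ enters every ball of
radius $\delta<1$ within $C\delta^{-C}$ steps. We also need a bound which does not
deteriorate with $\beta$.

\begin{lemma}\label{ergodic}
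There is $\kappa\in(0,1)$ such that
$\|\mathcal A_ne(u)-\int e(u)\|_{L^2}\le Cn^{-2\kappa}$ for all $u\in\mathcal P$ and
$n\ge1$.
\end{lemma}

\begin{proof}
If $[u]\le n^{a/2}$, this follows from \eqref{birkhoff}. Otherwise let
$p=\lceil n^b\rceil$, where $b=\min(1/2,a/(4\nu))$. For $0<j<p$, the Diophantine condition
gives $[u\circ T^j-u]\ge cj^{-\nu}[u]\ge cn^{a/4}$. We expand the square and use
\eqref{vdc} to get
\[
\|\mathcal A_pe(u)\|_{L^2}^2\le1/p+Cn^{-a\kappa_0/4}.
\]
Both $|\int e(u)|$ and $\|\mathcal A_ne(u)\|_{L^2}$ are at most
$\|\mathcal A_pe(u)\|_{L^2}+p/n$.
\end{proof}

Finally we recall how to smooth a set. Let $Z\subset\T^L$ and $0<\delta<1/2$. We convolve
the indicator function of the $\delta/2$-neighbourhood of $Z$ with a product of Fej\'er
kernels of degree $\lceil CL\delta^{-2}\rceil$. This gives a trigonometric polynomial
$\Psi$ of that degree in each variable, with coefficients bounded by $1$, such that
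\begin{equation}\label{smooth}
0\le\Psi\le1,\qquad\Psi\ge1/2\ \text{ on }Z,\qquad
\Psi\le\delta\ \text{ where }\dist(\cdot,Z)\ge\delta .
\end{equation}

\begin{proof}[Proof of Proposition \ref{sync}]
For $k\ge0$ we write $s=s_k$, and we choose
\[
(\ell,K)=\begin{cases}
(\lceil\log^2s\rceil,\ s^{40}),& s\le(\log\beta)^4,\\
(w_{k-1},\ w_{k-1}^{20}),& s>(\log\beta)^4.
\end{cases}
\]
Since $\beta$ is large, $k=0$ falls in the first case. In both cases $K\ge\ell^{20}$,
$K\ge s^{40}$ and $\log K\le C\sqrt s$. Let $S_{-1}=\T$, and let $S_k$ be the set of
$\tau\in S_{k-1}$ such that
\begin{equation}\label{Sk}
|\{\theta:[0,2\ell]\text{ is not stable}\}|\le K^{-1/3}.
\end{equation}
We prove the following by induction on $k$.
\begin{itemize}
\item[(a)] $|S_{k-1}\setminus S_k|\le K^{-1/3}$.
\item[(b)] There is $E_k$ with $|E_k|\le w_k^{-\kappa}$ such that $[0,w_k]$ contains a
$2^{-s^{10}}$-collapsing window whenever $\tau\in S_k$ and $\theta\notin E_k$. If
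$s>(\log\beta)^2$, then $E_k=\emptyset$.
\end{itemize}
The proposition then follows with $S=\bigcap_kS_k$.

\emph{Proof of (a).} It is enough to show that
\begin{equation}\label{goal}
|\{(\tau,\theta)\in S_{k-1}\times\T^d:[0,\ell]\text{ is not $K^{-5}$-collapsing}\}|
\le C\ell^2/K .
\end{equation}
Indeed, the same bound then holds for $[\ell,2\ell]$. By Lemma \ref{stable}, the window
$[0,2\ell]$ is stable outside a subset of $S_{k-1}\times\T^d$ of measure at most
$C\ell^2/K\le K^{-2/3}$, and Markov's inequality gives (a).

If $s>(\log\beta)^4$, then $s_{k-1}>(\log\beta)^2$. By (b) for $k-1$, the window
$[0,\ell]$ contains a $K^{-7}$-collapsing window for all $\tau\in S_{k-1}$ and all
$\theta$. So \eqref{goal} follows from Lemma \ref{wegner} and Lemma \ref{collapse}(3).

If $s\le(\log\beta)^4$, let $Z\subset\T^\ell$ be the set of words which are not
$K^{-5}$-collapsing. Take $\Psi$ as in \eqref{smooth}, with $\delta=e^{-\ell^2}$. A
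perturbation of the word by $\delta$ moves $g_{0,\ell}$ by at most
$C^\ell\delta\le K^{-6}$. So no word within distance $\delta$ of $Z$ is
$K^{-6}$-collapsing. By Lemma \ref{random}, the mean of $\Psi$ is at most
$\delta+CK^9\gamma^\ell\le1/K$. The polynomial $\Psi$ has at most $e^{C\ell^3}$
frequencies $\bm$, and their entries are bounded by $e^{C\ell^2}$. For $\bm\ne0$,
\eqref{um} and Definition \ref{admissible}(2) give $[u_\bm]\ge\beta\exp(-C\ell^C)$. Here
$\ell\le C(\log\log\beta)^2$ and $K\le(\log\beta)^{160}$. So \eqref{vdc} gives, for every
$\tau$,
\[
\int\Psi(\xi(\tau,\theta))\,d\theta\le1/K+\beta^{-\kappa_0/2}\le2/K .
\]
Since $\Psi\ge1/2$ on $Z$, this proves \eqref{goal}.

\emph{Proof of (b).} Let $m=s^{10}\le K^{1/4}$ and $\tau\in S_k$. Note that
$(2m+1)\ell\le w_k/2$.

Assume first that $s>(\log\beta)^2$. Since $2mK^{-1/3}<1$, \eqref{Sk} gives a point
$\theta_*$ at which the $2m$ windows in Lemma \ref{chain} are all stable. They are regular
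on the ball of radius $cK^{-10}/\beta\ge e^{-C\sqrt s}$ around $\theta_*$. Every orbit of
$T$ enters this ball within $e^{C\sqrt s}\le w_k/2$ steps. So Lemma \ref{chain} gives (b)
with $E_k=\emptyset$.

Assume now that $s\le(\log\beta)^2$. Let $Z\subset\T^{2\ell}$ be the set of words which
are not regular. Take $\Psi$ as in \eqref{smooth}, with $\delta=K^{-10}$. It has at most
$\exp(C\log^3s)$ frequencies $\bm$. Let $n=w_k/2$, and define
\[
E_k=\Big\{\theta:\ \sum_\bm\Big|\mathcal A_ne(u_\bm)(\theta)-\int e(u_\bm)\Big|>1/K\Big\},
\]
where the sum is over these frequencies. This set does not depend on $\tau$. By Lemma
\ref{ergodic},
\[
|E_k|\le CK\exp(C\log^3s)\,n^{-2\kappa}\le w_k^{-\kappa}.
\]
By \eqref{Sk} and \eqref{smooth}, the mean of $\Psi(\xi(\tau,\cdot))$ is at most
$K^{-1/3}+\delta$. Outside $E_k$, its Birkhoff average of length $n$ differs from its mean
by at most $1/K$. So for $\theta\notin E_k$ there are at most $3nK^{-1/3}$ indices
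$0\le j<n$ for which $[j,j+2\ell]$ is not regular. Since $m\ell\le K^{3/10}$, this number
is less than $\lfloor n/(2m\ell)\rfloor$. Hence there are $2m\ell$ consecutive indices
$j<n$ for which $[j,j+2\ell]$ is regular. Lemma \ref{chain} now gives (b), and the proof
is complete.
\end{proof}

\end{document}
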